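\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A delta symbol in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P55, 11H06, 11J13}
\keywords{Circle method, delta symbol, Kloosterman refinement, Farey dissection.}

\begin{abstract}
We construct a smooth delta symbol on $\Z^R$ for every $R\ge 1$, with moduli and arcs of the optimal size given by Dirichlet's approximation theorem. This provides a Kloosterman refinement of the circle method for any number of equations, which for general exponential sums was available only when $R\le 2$. Our weights are essentially bounded and are supported on nearly best approximations. A second, explicit formula is smooth in the modulus, as a double Kloosterman refinement requires. We also prove that for $R\ge 2$ the weights cannot be independent of the numerators.
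\end{abstract}

\maketitle

\section{Introduction}

The circle method detects the vanishing of an integer by integrating an additive character over the circle, and much of its strength depends on how the circle is divided. Kloosterman \cite{Kl} divided it into Farey arcs, which allowed him to add up the contributions of all fractions with a given denominator before taking absolute values. The modern form of this refinement is the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI}, developed further by Heath-Brown \cite{HB}. It rests on exchanging a divisor of an integer with its complementary divisor.

To be specific, let $\delta(n)$ equal $1$ if $n=0$ and $0$ otherwise. In the formulation of Marmon and Vishe \cite[Proposition 1.2]{MV}, the delta symbol reads
\begin{equation}\label{eq:dfi}
\delta(n)=\sum_{q\le Q}\ \sumstar_{a \bmod q}\int_{|w|\le Q^{\epsilon}/(qQ)}p_q(w)\,e\big((a/q+w)n\big)\,dw+O(Q^{-A}).
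\end{equation}
The weight $p_q$ does not depend on $a$, so one may exploit cancellation in the sum over $a$. This is the \emph{Kloosterman refinement}. The weight is also smooth in $q$, so one may exploit cancellation in the sum over $q$ as well. This is the \emph{double Kloosterman refinement}.

For a system of $R$ equations the circle becomes the torus $\R^R/\Z^R$. By Dirichlet's theorem, the torus is covered by boxes of side $2/(qQ^{1/R})$ centered at the rational points $a/q$ with $q\le Q$. These boxes overlap very unevenly, because rational points accumulate on rational subspaces of small height. The problem is to turn this covering into a partition of unity that still permits Kloosterman's averaging. Heath-Brown \cite{HB} posed it for $R=2$, and the question in higher dimensions is discussed in \cite[\S1.2]{LRV}.

Heath-Brown and Pierce \cite{HBP} and Pierce, Schindler and Wood \cite{PSW} carried out a Kloosterman refinement for several equations when the exponential sum is an absolute square, since overlaps are then harmless in an upper bound. Munshi \cite{Mu} nested two one-dimensional delta symbols, at the cost of larger moduli. Over $\mathbb F_q(t)$, Vishe \cite{Vi} found a Farey dissection in dimension two, which Glas \cite{Gl} extended to equations of different degrees. Over $\Q$, the case $R=2$ was solved by Li, Rydin Myerson and Vishe \cite[Theorem 1.2]{LRV}, whose weights are unchanged when $a$ is multiplied by a unit modulo $q$. To our knowledge no such formula was known for any $R\ge 3$. In this paper we solve the problem for all $R$.

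We first fix some notation. Let $R\ge1$ and $\epsilon>0$ be fixed, and let $D_1,\dots,D_R$ and $Q$ be real numbers with
\begin{equation}\label{eq:DQ}
Q=D_1\cdots D_R \ \text{ sufficiently large},\qquad D:=\min_i D_i\ge Q^{\epsilon}.
\end{equation}
The basic case is $D_i=Q^{1/R}$. A \emph{fraction} is a point $a/q$ with $q\ge1$, $a\in\Z^R$ and $\gcd(a_1,\dots,a_R,q)=1$, and a star on a sum indicates this coprimality. We measure how well $a/q$ approximates $a/q+w$ by
\[
\Delta(q,w):=q\Big(Q^{-2}+\sum_{i=1}^R D_i^2w_i^2\Big)^{1/2}.
\]
Thus $\Delta(q,w)\ll1$ means that $q\ll Q$ and $w_i\ll 1/(qD_i)$, which is the range of Dirichlet's theorem. The \emph{lattice of relations} of $a/q$ is
\[
\Lambda(a,q):=\{h\in\Z^R: h\cdot a\equiv 0 \bmod q\}.
\]
It has index $q$ in $\Z^R$, and $\Lambda(ca,q)=\Lambda(a,q)$ whenever $(c,q)=1$. Our main theorem is the following.

\begin{thm}\label{thm:main}
Assume \eqref{eq:DQ}. There are smooth functions $p_{\Lambda(a,q)}:\R^R\to\R$, depending on $a/q$ only through $\Lambda(a,q)$, such that for every $A>0$
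\begin{equation}\label{eq:partition}
\sum_{a/q}p_{\Lambda(a,q)}(\alpha-a/q)=1+O(Q^{-A})
\end{equation}
uniformly for $\alpha\in\R^R$, and
\begin{equation}\label{eq:delta}
\delta(n)=\sum_{q\le Q^{1+\epsilon}}\ \sumstar_{a\bmod q}\int_{\R^R}p_{\Lambda(a,q)}(w)\,e\big((a/q+w)\cdot n\big)\,dw+O(Q^{-A})
\end{equation}
uniformly for $n\in\Z^R$. They have the following properties.
\begin{enumerate}
\item If $p_{\Lambda(a,q)}(\alpha-a/q)\neq0$, then for every fraction $a'/q'$
\[
\Delta(q,\alpha-a/q)\le Q^{\epsilon}\min\{1,\Delta(q',\alpha-a'/q')\}.
\]
\item For every $\alpha\in\R^R$ and every multi-index $j=(j_1,\dots,j_R)$,
\[
\sum_{a/q}\big|p^{(j)}_{\Lambda(a,q)}(\alpha-a/q)\big|\ll Q^{\epsilon}\prod_{i=1}^R(QD_i)^{j_i}.
\]
\item If $\Delta(q,w)^2<DQ^{-1-\epsilon}$, then $p_{\Lambda(a,q)}(w)=1+O(Q^{-A})$.
\end{enumerate}
The implied constants depend at most on $R$, $\epsilon$, $A$ and $j$.
\end{thm}

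The support is best possible up to $Q^\epsilon$, since the regions $\Delta(q,w)\le\rho$ cover a part of the torus of measure $O(\rho^{R+1})$. To detect a vector with $n_i\ll X_i$, one takes $Q=(X_1\cdots X_R)^{1/(R+1)}$ and $D_i=X_i/Q$, provided that \eqref{eq:DQ} holds. By comparison, a product of $R$ copies of \eqref{eq:dfi} has modulus $(X_1\cdots X_R)^{1/2}$.

Theorem \ref{thm:main} gives something new even for $R=2$. In \cite{LRV} the sides are equal, and the weights are bounded in general by $O(Q/q)$. They are shown to be essentially $1$ when $q<Q^{1/2-\epsilon}$ and $|w|<q^{-1}Q^{-1-\epsilon}$. Our weights are $O(Q^\epsilon)$ everywhere, and for equal sides they are essentially $1$ when $q<Q^{3/4-\epsilon}$ and $|w|<q^{-1}Q^{-3/4-\epsilon}$.

Since the weights are small, they can be discarded once the average over units has been formed. This removes the positivity assumption from the approach of \cite{HBP,PSW}.

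\begin{cor}\label{cor:kloosterman}
Assume \eqref{eq:DQ}, and let $\Delta_0>0$ satisfy $\Delta_0^2<DQ^{-1-\epsilon}$. Let $\mathfrak m$ be the set of $\alpha\in\R^R/\Z^R$ such that $\Delta(q,\alpha-a/q)>\Delta_0$ for all fractions $a/q$. Then for every integrable $S:\R^R/\Z^R\to\mathbb C$,
\begin{multline*}
\int_{\mathfrak m}S(\alpha)\,d\alpha\ll Q^{\epsilon}\sum_{q}\frac1{\varphi(q)}\sumstar_{a\bmod q}\int_{\Delta_0<\Delta(q,w)\le Q^\epsilon}\Big|\sumstar_{c\bmod q}S\Big(\frac{ca}{q}+w\Big)\Big|\,dw\\
+Q^{-A}\|S\|_1 .
\end{multline*}
\end{cor}

For a double Kloosterman refinement we need weights in which $q$ appears as a smooth variable. We describe these explicitly. For $y>0$ put
\[
\vartheta(y):=\sum_{\nu\in\Z\setminus\{0\}}e^{-\pi\nu^2y^2},\qquad
\vartheta_k(y):=\begin{cases}\vartheta(y)&\text{if }0\le k<R-1,\\ \vartheta(y)-2\vartheta(2y)&\text{if }k=R-1.\end{cases}
\]

\begin{defi}\label{def:N}
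Let $\mathcal N$ be the set of lattices $N\subset\Z^R$ with $0\le \rk N\le R-1$ that are primitive sublattices of some $\Lambda(a,q)$. For $w\in\R^R$, let $|N|_w$ be the covolume of $N$ with respect to the quadratic form
\begin{equation}\label{eq:form}
h\longmapsto Q^2(h\cdot w)^2+\sum_{i=1}^R(h_i/D_i)^2,
\end{equation}
with $|0|_w=1$, and let $t_N(w):=(2|N|_w)^{1/(R+1-\rk N)}$. Put $b_0(w):=1$, and for $N\ne0$ put
\[
b_N(w):=-2\sum_{N'}b_{N'}(w)\,\vartheta\Big(\frac{t_{N'}(w)\,|N|_w}{|N'|_w}\Big),
\]
where $N'$ runs over the primitive sublattices of $N$ of corank one. Finally, let $\mathcal A_N(q)$ be the set of $a\bmod q$ with $\gcd(a,q)=1$ for which $N$ is a primitive sublattice of $\Lambda(a,q)$.
\end{defi}

\begin{thm}\label{thm:double}
Assume \eqref{eq:DQ}. Uniformly for $n\in\Z^R$,
\begin{multline}\label{eq:double}
\delta(n)=\sum_{N\in\mathcal N}\ \sum_{q\ge1}\ \sum_{a\in\mathcal A_N(q)}e\Big(\frac{a\cdot n}{q}\Big)\\
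\times\int_{\R^R}b_N(w)\,\vartheta_{\rk N}\Big(\frac{q\,\Delta(1,w)}{t_N(w)}\Big)e(w\cdot n)\,dw+O(Q^{-A}).
\end{multline}
The sums and the integral converge absolutely, and the part where $\Delta(q,w)>Q^\epsilon$ or $|N|_w>Q^\epsilon$ is $O(Q^{-A})$. If $D_1=\dots=D_R$, then
\begin{equation}\label{eq:mass}
\sum_{N\in\mathcal N}\sum_{q\ge1}\#\mathcal A_N(q)\int_{\R^R}\Big|b_N(w)\,\vartheta_{\rk N}\Big(\frac{q\,\Delta(1,w)}{t_N(w)}\Big)\Big|\,dw\ll Q^{\epsilon}.
\end{equation}
Moreover, for each $N$ and $n$ the series $\sum_q q^{-s}\sum_{a\in\mathcal A_N(q)}e(a\cdot n/q)$ has an Euler product.
\end{thm}

In \eqref{eq:double} the modulus enters the integral only as a dilation of the argument of a fixed smooth function.

One might hope for weights that do not depend on $a$ at all, as in \eqref{eq:dfi}. The obstacle to this when $R=2$ is described in \cite[Remark 1.4]{LRV}. Our last theorem shows that it cannot be overcome in any dimension $R\ge2$, even with arcs much wider than Dirichlet's.

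\begin{thm}\label{thm:no}
Let $R\ge2$, $0<\gamma\le1$ and $B>0$, and let $Q$ be sufficiently large in terms of these. For $q\le Q$, let $p_q$ be a function supported in $|w|\le Q^{-\gamma}/q$ with $\|p_q\|_1\le Q^B$. Then there is an $n\in\Z^R$ such that
\[
\Big|\delta(n)-\sum_{q\le Q}\ \sumstar_{a\bmod q}\int_{\R^R}p_q(w)\,e\big((a/q+w)\cdot n\big)\,dw\Big|>Q^{-5}.
\]
\end{thm}

\begin{rem}
Theorems \ref{thm:main} and \ref{thm:double} use different weights. We do not claim smoothness in $q$ for the first, or a pointwise bound $O(Q^\epsilon)$ for the second. We also do not treat any particular Diophantine system here. For smooth systems of $R$ quadratic forms, an asymptotic formula in $4R+1$ variables has recently been obtained by Kim and Yeon \cite{KY}.
\end{rem}

\subsection{Outline of the paper}

We describe the ideas and leave the estimates for later. In \S\ref{sec:prelim} we collect some facts about lattices. In \S\ref{sec:setup} we attach to $\alpha$ the usual unimodular lattice $L_\alpha\subset\R^{R+1}$ of Diophantine approximation (see Dani \cite{Da}). Fractions near $\alpha$ become short lines $\ell\subset L_\alpha$. A weight depends only on $\Lambda(a,q)$ and $w$ if it depends only on $\ell$ and the quotient $L_\alpha/\ell$. So we must write $1$ as a sum over lines, with weights that ignore how $L_\alpha$ is assembled from $\ell$ and $L_\alpha/\ell$. The standard way of making a partition of unity, dividing a bump function by the sum of all the bump functions, does not meet this requirement.

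In \S\ref{sec:poisson} we use Poisson summation instead, at a scale where the two zero vectors contribute unequally. This gives an identity of the shape
\[
1=\sum_{\text{lines}}(\text{weight})-\sum_{\text{hyperplanes}}(\text{weight}),
\]
in which each weight depends only on covolumes. In rank two a hyperplane is a line, and the two sums play the roles of a divisor and its complementary divisor in \eqref{eq:dfi}. In higher rank we apply the identity again inside each hyperplane. For $R=2$ this is parallel to \cite[\S3]{LRV}, where a duality of divisors is followed by a one-dimensional delta symbol.

The terms produced in this way are very large when the lattice is far from round. In \S\ref{sec:local} we avoid them by first passing to a hyperplane orthogonal to a very short dual vector, as in the reduction procedures of Lenstra \cite{Le} and Grayson \cite{Gr}. The important observation is that a very short dual vector is automatically orthogonal to every short line $\ell$. Hence it can be read off from the quotient by $\ell$, and for these vectors the standard normalization is allowed.

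In \S\ref{sec:double} we expand the recursion of \S\ref{sec:poisson} to prove Theorem \ref{thm:double}. Theorem \ref{thm:no} is proved in \S\ref{sec:no}, which is independent of the other sections.

\section{Notation and Preliminary Results}\label{sec:prelim}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $m=R+1$. Implied constants may depend on $R$, $\epsilon$, $A$ and the orders of derivatives, but never on a lattice.

A \emph{lattice} is a discrete subgroup $M$ of a Euclidean space, not necessarily of full rank. Unless stated otherwise, the space is $\R^m$. We write $|M|$ for the covolume of $M$ in its span, $M^*$ for its dual in that span, and $\lambda(M)$ for the length of a shortest nonzero vector. If $M$ has rank $r\ge1$, we put
\[
\sigma(M):=|M|^{1/r},\qquad \kappa(M):=\frac{\sigma(M)}{\lambda(M)},\qquad t(M):=(2|M|)^{1/r}.
\]
A sublattice $K\subset M$ is \emph{primitive} if $K=M\cap\R K$. A \emph{line} of $M$ is a primitive sublattice of rank one, and a \emph{hyperplane} is a primitive sublattice of corank one. These are always denoted by $\ell$ and $H$.

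\subsection{Geometry of numbers}
We refer to \cite{Ca} for background. If $K\subset M$ is primitive, then the orthogonal projection of $M$ to $K^\perp$ has covolume $|M|/|K|$, and its dual is $M^*\cap K^\perp$. The map $K\mapsto M^*\cap K^\perp$ is an inclusion-reversing bijection between the primitive sublattices of $M$ and those of $M^*$, and
\begin{equation}\label{eq:annihilator}
|M^*\cap K^\perp|=|K|/|M|.
\end{equation}
In particular, for $r\ge2$ the hyperplanes $H=M\cap u^\perp$ correspond to the pairs $\pm u$ of primitive vectors of $M^*$, and
\begin{equation}\label{eq:hyperplane}
|H|=|M|\,|u|,\qquad \sigma(H)=\sigma(M)\big(\sigma(M)|u|\big)^{1/(r-1)}.
\end{equation}

\begin{lem}\label{lem:gon}
Let $M$ have rank $r\ge2$, and let $y>0$.
\begin{enumerate}
\item We have $\kappa(M)\gg1$ and $\#\{x\in M:|x|\le y\sigma(M)\}\ll(1+y)^r\kappa(M)^r$.
\item We have $\#\{x\in M:|x|\le 2y\}\ll\#\{x\in M:|x|\le y\}$.
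\item We have $\kappa(M^*)\ll\kappa(M)^{r-1}$ and $\kappa(M)\ll\kappa(M^*)^{r-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first bound in (1) is Minkowski's theorem, and the second follows by packing balls of radius $\lambda(M)/2$. For (2), cover the ball of radius $2y$ by $O(1)$ balls of radius $y/2$, and take differences of the points in each. For (3), let $u$ be a shortest nonzero vector of $M^*$, so that $\sigma(M)|u|=1/\kappa(M^*)$. By Minkowski's theorem and \eqref{eq:hyperplane},
\[
\lambda(M)\le\lambda(H)\ll\sigma(H)=\sigma(M)\kappa(M^*)^{-1/(r-1)}.
\]
This is the first bound in (3), and the second follows on exchanging $M$ and $M^*$.
\end{proof}

The next lemma is Godement's convergence criterion for Eisenstein series \cite[Proposition II.1.5]{MW}, for the parabolic subgroup of $GL_R$ of type $(1,\dots,1,R-k)$. We use it only to prove \eqref{eq:mass}.

\begin{lem}\label{lem:flags}
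Let $1\le k<R$, and let $F_1\subset\dots\subset F_k$ run over the flags of primitive sublattices of $\Z^R$ with $\rk F_j=j$. Then $\sum\prod_{j\le k}|F_j|^{-s_j}$ converges if $s_k>R-k+1$ and $s_j>2$ for $j<k$.
\end{lem}

\subsection{Derivatives}
For $\beta\in\R^R$, let $g_\beta$ be the shear of $\R^m$ given by
\[
g_\beta(x_0,x_1,\dots,x_R):=(x_0,\ x_1+\beta_1x_0,\ \dots,\ x_R+\beta_Rx_0).
\]
We call a function $F$ of one or more lattices \emph{smooth} if it is a smooth function of $\beta$ when $g_\beta$ is applied to all its arguments. We write $\partial^jF$ for the derivative of multi-order $j$ at $\beta=0$.

\begin{lem}\label{lem:deriv}
Let $y(\beta)=c\,|g_\beta M_1|^{s_1}|g_\beta M_2|^{s_2}$, where $c>0$ and $|s_1|,|s_2|\le1$. Then every derivative of $\log y(\beta)$ of positive order is $O(1)$ for $|\beta|\le1$, uniformly in $c$, $M_1$ and $M_2$.
\end{lem}

\begin{proof}
If $M$ has rank $r$, then $|g_\beta M|/|M|=|(\wedge^rg_\beta)\xi|$ for a unit vector $\xi\in\wedge^r\R^m$. This is a smooth positive function of $(\beta,\xi)$, which ranges over a compact set.
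\end{proof}

\section{Setup of the Proof of Theorem \ref{thm:main}}\label{sec:setup}

We begin by expressing the required invariance in terms of lattices.

\begin{defi}\label{def:adm}
Suppose that $\ell$ is a line of both $M$ and $M'$. We write $M\sim_\ell M'$ if $M$ and $M'$ have the same orthogonal projection to $\ell^\perp$, or equivalently if $M^*\cap\ell^\perp=M'^*\cap\ell^\perp$. A function $F(\ell;M)$ is \emph{admissible} if $F(\ell;M)=F(\ell;M')$ whenever $M\sim_\ell M'$.
\end{defi}

Suppose that $M\sim_\ell M'$. Then $|M|=|M'|$. The hyperplanes of $M$ containing $\ell$ are the preimages of the hyperplanes of the common projection. They therefore correspond bijectively to the hyperplanes of $M'$ containing $\ell$, and corresponding hyperplanes satisfy
\begin{equation}\label{eq:corr}
H\sim_\ell H',\qquad \R H=\R H',\qquad |H|=|H'|.
\end{equation}

Our first step is an exact decomposition of $1$.

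\begin{prop}\label{prop:exact}
There are a smooth admissible function $P(\ell;M)$ and a function $P^+(\ell;M)\ge0$ such that for every lattice $M$ of rank $r\ge1$
\begin{equation}\label{eq:Psum}
\sum_{\ell\subset M}P(\ell;M)=1.
\end{equation}
Moreover $\partial^jP(\ell;M)\ll P^+(\ell;M)$ for all $j$, including $j=0$, and for all $A\ge0$
\begin{equation}\label{eq:Pplus}
\sum_{\ell\subset M}P^+(\ell;M)\Big(1+\frac{|\ell|}{\sigma(M)}\Big)^A\ll\kappa(M)^{r^3}.
\end{equation}
\end{prop}

Next we remove the dependence on $\kappa(M)$, at the cost of a negligible error.

\begin{prop}\label{prop:local}
Let $Z$ be sufficiently large in terms of $m$. There is a smooth admissible function $p(\ell;M)$ with the following properties, for every nonzero lattice $M$.
\begin{enumerate}
\item[(a)] If $p(\ell;M)\ne0$, then $|\ell|\le Z\sigma(M)$ and $|\ell|\ll Z^m\lambda(M)$.
\item[(b)] We have $\sum_{\ell\subset M}p(\ell;M)=1+O(Z^{-A})$ for all $A>0$.
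\item[(c)] We have $\sum_{\ell\subset M}|\partial^jp(\ell;M)|\ll Z^{m^4}$ for all $j$.
\end{enumerate}
\end{prop}

We prove these propositions in \S\ref{sec:poisson} and \S\ref{sec:local}. First we deduce our main theorem.

\subsection{Proof of Theorem \ref{thm:main}}
For $\alpha\in\R^R$ and $(q,a)\in\Z\times\Z^R$, let
\[
x_\alpha(q,a):=\Big(\frac qQ,\ D_1(q\alpha_1-a_1),\ \dots,\ D_R(q\alpha_R-a_R)\Big).
\]
These vectors form a lattice $L_\alpha$, which has covolume $1$ by \eqref{eq:DQ}. Its dual consists of the vectors
\[
u_\alpha(h_0,h):=\Big(Q(h_0-h\cdot\alpha),\ \frac{h_1}{D_1},\ \dots,\ \frac{h_R}{D_R}\Big),\qquad (h_0,h)\in\Z\times\Z^R,
\]
and $u_\alpha(h_0,h)\cdot x_\alpha(q,a)=h_0q-h\cdot a$.

The lines of $L_\alpha$ with $q=0$ have $|\ell|\ge D\ge Q^\epsilon$. The other lines are $\ell=\Z x_\alpha(q,a)$, one for each fraction $a/q$. Writing $w=\alpha-a/q$, we have
\begin{equation}\label{eq:line}
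x_\alpha(q,a)=q\,(Q^{-1},D_1w_1,\dots,D_Rw_R),\qquad |\ell|=\Delta(q,w),
\end{equation}
and
\begin{equation}\label{eq:relations}
L_\alpha^*\cap\ell^\perp=\Big\{\Big(-Q\,h\cdot w,\ \frac{h_1}{D_1},\ \dots,\ \frac{h_R}{D_R}\Big):h\in\Lambda(a,q)\Big\}.
\end{equation}
Since $q$ is the index of $\Lambda(a,q)$, both $\ell$ and \eqref{eq:relations} are determined by $\Lambda(a,q)$ and $w$. We apply Proposition \ref{prop:local} with $Z=Q^{\epsilon/(2m^4)}$. By admissibility, we may define
\[
p_{\Lambda(a,q)}(w):=p(\ell;L_{a/q+w}).
\]

By (a), the lines with $q=0$ have weight zero, and property (1) holds. Then (b) gives \eqref{eq:partition}. Multiplying by $e(\alpha\cdot n)$, integrating over $[0,1]^R$ and unfolding the sum over $a$, we obtain \eqref{eq:delta}. Since $x_{\alpha+v}(q,a)=g_\beta x_\alpha(q,a)$ with $\beta_i=QD_iv_i$, property (2) follows from (c).

Now let $a'/q'\ne a/q$. The $2\times2$ minor of $x_\alpha(q,a)$ and $x_\alpha(q',a')$ in the coordinates $0$ and $i$ is $D_i(q'a_i-qa_i')/Q$, which is nonzero for some $i$. Hence
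\begin{equation}\label{eq:spacing}
\Delta(q,\alpha-a/q)\,\Delta(q',\alpha-a'/q')\ge D/Q.
\end{equation}
If $\Delta(q,\alpha-a/q)^2<DQ^{-1-\epsilon}$, it follows that $\Delta(q',\alpha-a'/q')>Q^\epsilon\Delta(q,\alpha-a/q)$. By (1), no fraction other than $a/q$ contributes to \eqref{eq:partition}. This proves (3). \qed

\subsection{Proof of Corollary \ref{cor:kloosterman}}
Restrict the sum in \eqref{eq:partition} to the fractions with $\Delta(q,\alpha-a/q)>\Delta_0$. If $\alpha\in\mathfrak m$, this changes nothing. If $\alpha\notin\mathfrak m$, the restricted sum vanishes by the argument following \eqref{eq:spacing}. Thus
\begin{multline*}
\int_{\mathfrak m}S(\alpha)\,d\alpha=\sum_q\sumstar_{a\bmod q}\int_{\Delta(q,w)>\Delta_0}p_{\Lambda(a,q)}(w)S\Big(\frac aq+w\Big)dw\\
+O(Q^{-A}\|S\|_1).
\end{multline*}
We replace $a$ by $ca$ and average over the units $c$ modulo $q$, which leaves the weight unchanged. The corollary then follows from properties (1) and (2). \qed

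\section{Proof of Proposition \ref{prop:exact} -- an exact identity}\label{sec:poisson}

\begin{lem}\label{lem:poisson}
If $M$ has rank $r\ge2$ and $t=t(M)$, then
\[
1=\sum_{\ell\subset M}\vartheta\Big(\frac{|\ell|}{t}\Big)-2\sum_{H\subset M}\vartheta\Big(\frac{t|H|}{|M|}\Big).
\]
\end{lem}

\begin{proof}
Since $t^r/|M|=2$, Poisson summation gives
\[
\sum_{x\in M}e^{-\pi|x|^2/t^2}=2\sum_{u\in M^*}e^{-\pi t^2|u|^2}.
\]
The zero vectors contribute $1$ on the left and $2$ on the right. We group the other vectors according to the lines they span, and apply \eqref{eq:hyperplane} on the right.
\end{proof}

We put $P(\ell;\ell)=P^+(\ell;\ell)=1$. For $M$ of rank $r\ge2$ and $t=t(M)$, we define
\begin{align}
P(\ell;M)&:=\vartheta\Big(\frac{|\ell|}{t}\Big)-2\sum_{\ell\subset H\subset M}\vartheta\Big(\frac{t|H|}{|M|}\Big)P(\ell;H),\label{eq:Pdef}\\
P^+(\ell;M)&:=\vartheta\Big(\frac{|\ell|}{2t}\Big)+2\sum_{\ell\subset H\subset M}\vartheta\Big(\frac{t|H|}{2|M|}\Big)P^+(\ell;H).\label{eq:Pplusdef}
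\end{align}
Both functions are invariant under scaling. Since $\vartheta$ is decreasing, \eqref{eq:Pplusdef} majorizes \eqref{eq:Pdef} term by term.

We first prove \eqref{eq:Pplus} by induction on $r$, the case $r=1$ being trivial. We may assume that $\sigma(M)=1$, so that $1<t<2$. By Lemma \ref{lem:gon}(1), the first term of \eqref{eq:Pplusdef} contributes at most
\[
\sum_{x\in M}e^{-\pi|x|^2/16}(1+|x|)^A\ll\kappa(M)^r.
\]
Let $H$ correspond to the primitive vector $u\in M^*$. Then $\sigma(H)\le1+|u|$ by \eqref{eq:hyperplane}, and $\lambda(H)\ge\lambda(M)$. Hence
\[
\kappa(H)\le(1+|u|)\kappa(M),\qquad 1+|\ell|\le(2+|u|)\Big(1+\frac{|\ell|}{\sigma(H)}\Big).
\]
By the induction hypothesis and Lemma \ref{lem:gon}(1) and (3), the second term of \eqref{eq:Pplusdef} contributes
\begin{align*}
&\ll\kappa(M)^{(r-1)^3}\sum_{u\in M^*}e^{-\pi|u|^2/4}(2+|u|)^{A+r^3}\\
&\ll\kappa(M)^{(r-1)^3}\kappa(M^*)^r\ll\kappa(M)^{(r-1)^3+r(r-1)}\ll\kappa(M)^{r^3}.
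\end{align*}
This proves \eqref{eq:Pplus}, and shows that all our sums converge absolutely.

We may therefore sum \eqref{eq:Pdef} over $\ell$ and exchange the sums over $\ell$ and $H$. Then \eqref{eq:Psum} follows from Lemma \ref{lem:poisson} by induction. Admissibility follows by induction from \eqref{eq:corr}.

It remains to consider derivatives. When the recursion is expanded, $P(g_\beta\ell;g_\beta M)$ becomes a sum over chains of sublattices of $M$. Each term is a power of $-2$ times a product of fewer than $m$ factors $\vartheta(y(\beta))$, with $y(\beta)$ as in Lemma \ref{lem:deriv}. By that lemma, $y(\beta)\ge\frac23y(0)$ in a neighborhood of $\beta=0$ that is the same for all terms. Also
\[
\Big(y\frac{d}{dy}\Big)^k\vartheta(y)\ll_k\vartheta(3y/4).
\]
Hence every derivative of $\vartheta(y(\beta))$ is $O(\vartheta(y(0)/2))$ in this neighborhood. So the differentiated series is dominated there by a constant multiple of the series for $P^+(\ell;M)$. This shows that $P$ is smooth and that $\partial^jP\ll P^+$. \qed

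\section{Proof of Proposition \ref{prop:local} -- bounded weights}\label{sec:local}

Fix a smooth function $\eta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Let $M$ have rank $r\ge2$. We call $u\in M^*$ \emph{short} if $0<Z\sigma(M)|u|<1$. Since $u\cdot x$ is an integer for $x\in M$, we have
\begin{equation}\label{eq:key}
u\cdot x=0\qquad\text{if $u$ is short, $x\in M$ and $|x|\le Z\sigma(M)$.}
\end{equation}
Define
\[
T(M):=\sum_{u\in M^*\setminus\{0\}}\eta\big(Z\sigma(M)|u|\big),\qquad \phi(T):=\frac{1-\eta(T)}{T},
\]
with $\phi(0)=0$, and for each hyperplane $H$ define
\[
c(H;M):=\phi(T(M))\sum_{\substack{u\in M^*\setminus\{0\}\\ u\perp H}}\eta\big(Z\sigma(M)|u|\big).
\]
Only short vectors contribute to these sums. We have $c(H;M)\ge0$ and
\begin{equation}\label{eq:convex}
\eta(T(M))+\sum_{H\subset M}c(H;M)=1.
\end{equation}
We put $p(\ell;\ell)=1$, and for $r\ge2$ we define
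\begin{equation}\label{eq:pdef}
p(\ell;M):=\eta(T(M))\,\eta\Big(\frac{|\ell|}{Z\sigma(M)}\Big)P(\ell;M)+\sum_{\ell\subset H\subset M}c(H;M)\,p(\ell;H).
\end{equation}
The sums over $u$ and $H$ are locally finite in $\beta$, so $p$ is smooth. The next lemma describes the two terms of \eqref{eq:pdef}.

\begin{lem}\label{lem:branches}
Let $M$ have rank $r\ge2$.
\begin{enumerate}
\item If $T(M)<1$, then $\kappa(M)\ll Z^{r-1}$. If $T(M)\ge1$, then $\partial^j\big(\eta(T(M))\big)=0$ for all $j$.
\item If $c(H;M)\ne0$, then $\sigma(H)\le\sigma(M)$ and $\lambda(H)=\lambda(M)$.
\item For all $j$, we have $\partial^j\big(\eta(T(M))\big)\ll1$ and $\sum_H|\partial^jc(H;M)|\ll1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $T(M)<1$, then no nonzero $u\in M^*$ has $Z\sigma(M)|u|\le\frac12$. Thus $\kappa(M^*)<2Z$, and Lemma \ref{lem:gon}(3) gives the first claim of (1). The second claim holds because $\eta$ and all its derivatives vanish on $[1,\infty)$.

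If $c(H;M)\ne0$, then the primitive vector $u\perp H$ is short, so $\sigma(H)\le\sigma(M)$ by \eqref{eq:hyperplane}. Since $Z$ is large, Minkowski's theorem gives $\lambda(M)\le Z\sigma(M)$. So a shortest vector of $M$ lies in $H$ by \eqref{eq:key}. This proves (2).

For (3), write $T=T(M)$. By Lemma \ref{lem:gon}(2), the number of short vectors is
\[
\ll\#\{u\in M^*:Z\sigma(M)|u|\le\tfrac12\}\le1+T.
\]
For $u\perp H$, the quantity $Z\sigma(M)|u|$ is a constant multiple of $|M|^{1/r-1}|H|$. By Lemma \ref{lem:deriv}, each derivative of $\eta(Z\sigma(M)|u|)$ is $O(1)$, and it vanishes unless $u$ is short. Hence $\partial^jT\ll1+T$. Since
\[
\eta^{(k)}(T)\ll(1+T)^{-k},\qquad \phi^{(k)}(T)\ll(1+T)^{-1-k},
\]
the chain rule gives $\partial^j(\eta(T))\ll1$ and $\partial^j(\phi(T))\ll(1+T)^{-1}$. The bound for $\sum_H|\partial^jc(H;M)|$ now follows from the product rule.
\end{proof}

We prove the assertions of the proposition by induction on $r$. All of them are trivial for $r=1$.

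\subsection{Support}
If the first term of \eqref{eq:pdef} is nonzero, then by Lemma \ref{lem:branches}(1)
\[
|\ell|\le Z\sigma(M)=Z\kappa(M)\lambda(M)\ll Z^r\lambda(M).
\]
If $c(H;M)p(\ell;H)\ne0$, then the induction hypothesis and Lemma \ref{lem:branches}(2) give $|\ell|\le Z\sigma(H)\le Z\sigma(M)$ and $|\ell|\ll Z^m\lambda(H)=Z^m\lambda(M)$. This proves (a).

\subsection{Admissibility}
Let $M\sim_\ell M'$, so that $\sigma(M)=\sigma(M')$. If $|\ell|>Z\sigma(M)$, then $p(\ell;M)=p(\ell;M')=0$ by (a). Otherwise, \eqref{eq:key} shows that all short vectors of $M^*$ and of $M'^*$ lie in the common lattice $M^*\cap\ell^\perp=M'^*\cap\ell^\perp$. Thus $M^*$ and $M'^*$ have the same short vectors. It follows that $T(M)=T(M')$, and that $c(H;M)=c(H';M')$ for $H$ and $H'$ as in \eqref{eq:corr}. Since $P$ is admissible, and $p(\ell;H)=p(\ell;H')$ by induction, we obtain $p(\ell;M)=p(\ell;M')$.

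\subsection{The sum of the weights}
Suppose that $T(M)<1$. By \eqref{eq:Pplus} and Lemma \ref{lem:branches}(1), for all $A\ge0$ we have
\begin{equation}\label{eq:core}
\sum_{\ell\subset M}P^+(\ell;M)\Big(1+\frac{|\ell|}{\sigma(M)}\Big)^A\ll Z^{m^4}.
\end{equation}
The exponent on the right does not depend on $A$, so the lines with $|\ell|\ge Z\sigma(M)/2$ contribute $O(Z^{-A})$ to \eqref{eq:Psum} for every $A$. Hence
\[
\sum_{\ell\subset M}\eta\Big(\frac{|\ell|}{Z\sigma(M)}\Big)P(\ell;M)=1+O(Z^{-A}).
\]
If $T(M)\ge1$, the first term of \eqref{eq:pdef} vanishes. In both cases, \eqref{eq:convex} and the induction hypothesis show that $\sum_\ell p(\ell;M)$ is a convex combination of numbers of the form $1+O(Z^{-A})$. This proves (b).

\subsection{Derivatives}
Differentiate \eqref{eq:pdef} by the product rule, take absolute values and sum over $\ell$. The first term contributes only if $T(M)<1$. In that case it contributes $O(Z^{m^4})$ by Lemmas \ref{lem:deriv} and \ref{lem:branches}(3), the bound $\partial^jP\ll P^+$, and \eqref{eq:core}. The second term contributes
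\[
\ll\sum_{j'+j''=j}\ \sum_{H\subset M}|\partial^{j'}c(H;M)|\sum_{\ell\subset H}|\partial^{j''}p(\ell;H)|\ll Z^{m^4},
\]
by Lemma \ref{lem:branches}(3) and induction. This proves (c), and completes the proof of the proposition. \qed

\section{Proof of Theorem \ref{thm:double} -- smooth dependence on the modulus}\label{sec:double}

\subsection{The formula}
We apply Proposition \ref{prop:exact} to $L_\alpha$. Since $\lambda(L_\alpha)\ge1/Q$, we have
\begin{equation}\label{eq:crude}
\sum_{\ell\subset L_\alpha}P^+(\ell;L_\alpha)(1+|\ell|)^A\ll Q^{m^3}
\end{equation}
uniformly in $\alpha$. So the lines with $|\ell|\ge Q^\epsilon$ contribute $O(Q^{-A})$ in absolute value. These include all the lines with $q=0$.

If $M$ has rank two, then $t(M)^2=2|M|$, and \eqref{eq:Pdef} reads $P(\ell;M)=\vartheta_{R-1}(|\ell|/t(M))$. Expanding the recursion, we find that
\begin{equation}\label{eq:chains}
P(\ell;L_\alpha)=\sum_{k=0}^{R-1}\ \sum_{L_\alpha=M_0\supset\dots\supset M_k\supset\ell}(-2)^k\,\vartheta_k\Big(\frac{|\ell|}{t(M_k)}\Big)\prod_{j=0}^{k-1}\vartheta(y_j),
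\end{equation}
where $M_{j+1}$ is a hyperplane of $M_j$ and $y_j=t(M_j)|M_{j+1}|/|M_j|$. The sum of the absolute values of the terms is $O(P^+(\ell;L_\alpha))$.

Let $\ell$ correspond to $a/q$, and let $w=\alpha-a/q$. By \eqref{eq:relations}, the lattice $L_\alpha^*\cap\ell^\perp$ is $\Lambda(a,q)$ with the quadratic form \eqref{eq:form}. Taking annihilators, the chains in \eqref{eq:chains} correspond to the chains $0=N_0\subset\dots\subset N_k$ of primitive sublattices of $\Lambda(a,q)$ with $\rk N_j=j$. By \eqref{eq:annihilator} we have $|M_j|=|N_j|_w$, and so $t(M_j)=t_{N_j}(w)$. Grouping the chains according to $N=N_k$ gives
\[
P(\ell;L_\alpha)=\sum_{\substack{N\in\mathcal N\\ a\in\mathcal A_N(q)}}b_N(w)\,\vartheta_{\rk N}\Big(\frac{q\,\Delta(1,w)}{t_N(w)}\Big).
\]
In particular the series defining $b_N(w)$ converges. We insert this in \eqref{eq:Psum}, multiply by $e(\alpha\cdot n)$, and integrate over $[0,1]^R$. This gives \eqref{eq:double}. Absolute convergence and the bound for the part with $\Delta(q,w)>Q^\epsilon$ follow from \eqref{eq:crude}.

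Next let $Y=\max\{1,y_0,\dots,y_{k-1}\}$. By \eqref{eq:hyperplane} we have $\sigma(M_{j+1})\le Y\sigma(M_j)$, and hence $|N|_w=|M_k|\le Y^{m^2}$. So $|N|_w>Q^\epsilon$ forces $y_j>Q^{\epsilon/m^2}$ for some $j$. Since $\vartheta(y)\le e^{-y^2}\vartheta(y/2)$, these chains contribute $O(Q^{-A})$ by \eqref{eq:crude}.

For the Euler product, write $a/q\equiv\sum_p a_p/p^{v_p(q)}\pmod{\Z^R}$ by the Chinese remainder theorem. Then $\Lambda(a,q)\otimes\Z_p=\Lambda(a_p,p^{v_p(q)})\otimes\Z_p$. The condition $a\in\mathcal A_N(q)$ says that $\Lambda(a,q)\cap\Q N=N$, and this holds if and only if it holds after tensoring with every $\Z_p$. Thus the sum over $a$ is a product over all primes $p$ of factors that depend on $q$ only through $v_p(q)$. The factor with $v_p(q)=0$ equals $1$ for all but finitely many $p$. This gives the Euler product.

\subsection{The total mass}
Now let $D_i=D=Q^{1/R}$ for all $i$. The bounds above hold for every sufficiently small $\epsilon$, so it is enough to prove \eqref{eq:mass} with $Q^{O(\epsilon)}$ on the right. We fix $k\le R-1$ and expand $b_N$ as a sum over chains $N_1\subset\dots\subset N_k=N$. Put $V_j=|N_j|_w$ and $\Delta=\Delta(q,w)$. By the preceding argument we may assume that $\Delta\le Q^\epsilon$ and that $V_j\le Q^\epsilon$ for all $j$.

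Since $\vartheta(y)\le1/y$, the term of \eqref{eq:chains} belonging to this chain is
\begin{equation}\label{eq:term}
\ll\frac{t_{N_k}(w)}{V_k\Delta}\prod_{j=0}^{k-1}\frac1{t_{N_j}(w)}\ll\frac{Q^{O(\epsilon)}}{V_1\cdots V_k\,\Delta}.
\end{equation}
Let $F_j=\Z^R\cap\Q N_j$ and $d_j=[F_j:N_j]$. Choose an orthonormal basis of $\R^R$ whose first $j$ vectors span $\R F_j$ for each $j\le k$, and let $z_1,\dots,z_R$ be the coordinates of $z=QDw$. Then $dw=Q^{-R-1}dz$, and
\[
V_j=\frac{d_j|F_j|}{D^j}\,(1+z_1^2+\dots+z_j^2)^{1/2},\qquad \Delta=\frac qQ\,(1+|z|^2)^{1/2}.
\]
In particular
\begin{equation}\label{eq:ranges}
d_j|F_j|\le Q^\epsilon D^j,\qquad q\le Q^{1+\epsilon},\qquad |z|\le Q^{1+\epsilon}/q.
\end{equation}
When we integrate \eqref{eq:term}, the variables $z_1,\dots,z_k$ and $z_R$ each contribute a logarithm. The other $R-k-1$ variables each contribute $O(Q^{1+\epsilon}/q)$. So the integral over $w$ is
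\begin{equation}\label{eq:integral}
\ll Q^{-R-1+O(\epsilon)}\Big(\frac Qq\Big)^{R-k}\prod_{j=1}^k\frac{D^j}{d_j|F_j|}.
\end{equation}

The chain is determined by $a/q$ and the flag $(F_j)$, since $N_j=F_j\cap\Lambda(a,q)$. Fix $q$, the flag and the indices $d_j$, and choose a basis $e_1,\dots,e_R$ of $\Z^R$ such that $e_1,\dots,e_j$ generate $F_j$. Then $d_j\,e_j\cdot a\equiv0\pmod q$ for $j\le k$, so there are at most $d_1\cdots d_k\,q^{R-k}$ choices of $a\bmod q$. Summing \eqref{eq:integral} over $a$, and then over $q$ and the $d_j$ in the ranges \eqref{eq:ranges}, we obtain
\[
\ll Q^{-k+O(\epsilon)}\sum_{\substack{F_1\subset\dots\subset F_k\\ |F_j|\le Q^\epsilon D^j}}\ \prod_{j=1}^k\frac{D^{2j}}{|F_j|^2}.
\]
For $k=0$ this is $Q^{O(\epsilon)}$. For $k\ge1$ it is
\[
\ll Q^{-k+O(\epsilon)}D^{k(k+1)}D^{k(R-k-1)}\sum_{F_1\subset\dots\subset F_k}\frac1{|F_k|^{R-k-1}}\prod_{j=1}^k\frac1{|F_j|^{2+\epsilon}}.
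\]
The last sum converges by Lemma \ref{lem:flags}, and the powers of $D$ multiply to $D^{kR}=Q^k$. This proves \eqref{eq:mass}. \qed

\section{Proof of Theorem \ref{thm:no} -- dependence on the numerators}\label{sec:no}

In this section the implied constants may depend on $\gamma$ and $B$. Suppose that the conclusion fails. By M\"obius inversion,
\[
\sumstar_{a\bmod q}e(a\cdot n/q)=\sum_{d\mid q,\ d\mid n}\mu(q/d)\,d^R,
\]
where $d\mid n$ means that $d$ divides every coordinate of $n$. Hence for all $n\in\Z^R$
\begin{equation}\label{eq:divisors}
\Big|\delta(n)-\sum_{d\le Q,\ d\mid n}f_d(n)\Big|\le Q^{-5},
\end{equation}
where
\[
f_d(x):=d^R\sum_{k\le Q/d}\mu(k)\int_{\R^R}p_{dk}(w)\,e(w\cdot x)\,dw.
\]
We show by induction on $d$ that all the $f_d$ are small, using the fact that primitive vectors are plentiful when $R\ge2$.

We have $|f_d|\le Q^{R+B}$, and the frequencies of $f_d$ lie in the ball of radius $\rho=Q^{-\gamma}/d\ge Q^{-2}$. Put
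\[
W(x):=1+\frac{|x|}{Q^2},\qquad G_d:=\sup_{x\in\R^R}\frac{|f_d(x)|}{W(x)}.
\]
Let $\psi$ be a fixed Schwartz function whose Fourier transform equals $1$ on the unit ball. Then $f_d$ equals its convolution with $\rho^R\psi(\rho\,\cdot)$. Since $W(x-y)\le W(x)(1+\rho|y|)$, it follows that
\begin{equation}\label{eq:bernstein}
|\nabla f_d(x)|\ll\rho\,G_dW(x).
\end{equation}

If $|x|>Q^{R+B+7}$, then $|f_d(x)|/W(x)\le Q^{-5}$. Suppose that $|x|\le Q^{R+B+7}$. Choose a nonzero integer $v_1$ within $1$ of $x_1/d$. By the sieve of Eratosthenes, every interval of length greater than $\tau(|v_1|)|v_1|/\varphi(|v_1|)$ contains an integer coprime to $v_1$, where $\tau$ is the divisor function. This length is $O(Q^{\gamma/2})$. Choosing $v_2$ in this way and rounding the other coordinates, we obtain a primitive vector $v\in\Z^R$ with $|x-dv|\ll dQ^{\gamma/2}$.

We apply \eqref{eq:divisors} with $n=dv$. The divisors of $n$ are exactly those of $d$, so
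\[
|f_d(n)|\le Q^{-5}+W(n)\sum_{d'\mid d,\ d'<d}G_{d'}.
\]
On the segment from $x$ to $n$ we have $W=(1+O(Q^{-1/2}))W(x)$. By \eqref{eq:bernstein},
\[
|f_d(x)-f_d(n)|\ll Q^{-\gamma/2}G_dW(x).
\]
Dividing by $W(x)$ and taking the supremum over all $x$, we find for large $Q$ that
\[
G_d\le2Q^{-5}+2\sum_{d'\mid d,\ d'<d}G_{d'}.
\]
Since $\sum_{k\ge2}k^{-3}<\frac14$, induction gives $G_d\le4d^3Q^{-5}$ for all $d\le Q$. Now \eqref{eq:divisors} with $n=0$ yields
\[
1-Q^{-5}\le\sum_{d\le Q}G_d\le\frac4Q,
\]
which is false for large $Q$. \qed

\end{document}
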